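\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\ringO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Homol}{\operatorname{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cusp}{\mathrm{cusp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoreme}{Théorème}[section]

\begin{document}

\title[The Bianchi group over the Eisenstein integers]{Cohomology of the Bianchi group over the Eisenstein integers, in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
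We prove that every cuspidal Bianchi eigenform over $\Q(\sqrt{-3})$ for the principal congruence subgroup of level $3$ is a base change from $\Q$, whatever its weight. We deduce the dimension of the space of level one Bianchi cusp forms over this field in every weight, in the shape of a rational Poincaré series. This settles a question of Finis, Grunewald and Tirao for this field. The proof combines a congruence for the Hecke eigenvalues, uniform in the weight, with a bound on $3$-adic Sen weights.

\medskip\noindent
\textsc{Résumé.} \textbf{Cohomologie du groupe de Bianchi sur les entiers d'Eisenstein, en tout poids.} Nous démontrons que toute forme de Bianchi propre et cuspidale sur $\Q(\sqrt{-3})$, pour le sous-groupe de congruence principal de niveau $3$, provient de $\Q$ par changement de base. Il en résulte une formule de dimension en niveau un, valable en tout poids.
\end{abstract}

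\maketitle

\section{Version française abrégée}

Soient $\ringO$ l'anneau des entiers de $K=\Q(\sqrt{-3})$, $\Gamma=\SL_2(\ringO)$ et $E_n=\Sym^n\C^2\otimes\overline{\Sym^n\C^2}$. La cohomologie cuspidale de $\Gamma$ à coefficients dans $E_n$ s'identifie à l'espace des formes de Bianchi cuspidales de poids $n+2$.

\subsection*{Cohomologie de groupes}
La proposition~\ref{series} en donne la dimension pour tout $n$ :
$$\sum_{n\ge0}\dim\Homol^1_\cusp(\Gamma;E_n)\,t^n=\frac{t^6(1+t)}{(1-t^3)(1-t^4)}.$$
Elle découle de l'énoncé suivant.

\begin{theoreme}[cf. theorem~\ref{basechange}]
Pour tout $n$, toute forme propre dans $\Homol^1_\cusp(\Gamma(3);E_n)$ est le changement de base d'une forme modulaire classique.
\end{theoreme}

\subsection*{Congruences et représentations galoisiennes}
Un calcul de symboles modulaires sur un complexe à douze sommets montre que les valeurs propres de Hecke vérifient une congruence d'Eisenstein modulo $3\sqrt{-3}$ (théorème~\ref{congruence}). Les représentations galoisiennes $3$-adiques associées restent donc dans un petit polydisque, indépendant du poids. Sur ce polydisque, l'égalité des poids de Sen aux deux plongements de $K$ entraîne l'invariance par la conjugaison complexe (théorème~\ref{rigidity}).

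\section{Introduction}

We determine the cuspidal cohomology of one Bianchi group for all of its coefficient modules. Let $\ringO$ be the ring of integers of $K=\Q(\sqrt{-3})$, let $\p=\sqrt{-3}\,\ringO$, and let $\Gamma=\SL_2(\ringO)$. We write $\Gamma(\mathfrak a)$ for the principal congruence subgroup of level $\mathfrak a$, so that $\Gamma(3)=\Gamma(\p^2)$. Among the irreducible finite-dimensional representations of $\SL_2(\C)$, only the modules
$$E_n=\Sym^n\C^2\otimes\overline{\Sym^n\C^2}$$
can carry cuspidal cohomology, and $\Homol^1_\cusp(\Gamma;E_n)$ is the space of Bianchi cusp forms of level one and weight $n+2$, see \cite{Harder}.

Above degree $2$, the homology of a Bianchi group is governed by its finite subgroups \cite{Rahm}. The cuspidal part lies in degrees $1$ and $2$ and is out of reach of that method. The trace formula does not give its dimension either, because $\SL_2(\C)$ has no discrete series. Finis, Grunewald and Tirao \cite{FGT} counted the classes lifted from classical modular forms, which gives a lower bound linear in $n$. Their machine computations, and those of Rahm and \c{S}eng\"un \cite{RS}, found very few other classes, and they asked whether, for a fixed field, the lifts exhaust the cuspidal cohomology for almost all $n$. The upper bound $O(n^2/\log n)$ of \cite{FGT} was lowered to $O(n^{5/3+\varepsilon})$ by Marshall \cite{Marshall}, to $O(n^{3/2+\varepsilon})$ by Hu \cite{Hu}, and to $O(n)$ by Fu \cite{Fu}. To our knowledge, neither the dimension nor its leading coefficient was known for any Bianchi group.

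\subsection*{Group cohomology}
We express the dimensions by Poincaré series.

\begin{proposition}\label{series}
For $\Gamma=\SL_2(\ringO)$, we have
\begin{align*}
\sum_{n\ge0}\dim\Homol^1_\cusp(\Gamma;E_n)\,t^n&=\frac{t^6(1+t)}{(1-t^3)(1-t^4)},\\
\sum_{n\ge0}\dim\Homol^1(\Gamma;E_n)\,t^n&=\frac{t^2+t^7}{(1-t^3)(1-t^4)}.
\end{align*}
In particular, both dimensions are $n/6+O(1)$.
\end{proposition}

As $E_n$ is self-dual, the second series also describes the homology $\Homol_1(\Gamma;E_n)$. The first values are
$$\begin{array}{l|ccccccccccccccc}
n&0&1&2&3&4&5&6&7&8&9&10&11&12&13&14\\ \hline
\dim\Homol^1_\cusp&0&0&0&0&0&0&1&1&0&1&2&1&1&2&2\\
\dim\Homol^1&0&0&1&0&0&1&1&1&1&1&2&2&1&2&3
\end{array}$$

To explain these formulae, we pass to $\Gamma(3)$. The six units of $\ringO$ map bijectively onto $(\ringO/3)^\times$. So each prime ideal other than $\p$ has a unique generator $l\equiv1 \bmod 3$, and the letter $l$ always denotes such a generator. An \emph{eigenform} is a common eigenvector in $\Homol^1_\cusp(\Gamma(3);E_n)$ of the Hecke operators $T_l$. Its eigenvalues are written $a_l$, and $N(l)=l\bar l$. The main result is the following.

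\begin{theorem}\label{basechange}
For every $n\ge0$, every eigenform in $\Homol^1_\cusp(\Gamma(3);E_n)$ satisfies $a_l=a_{\bar l}$ for all $l$. Its automorphic representation is the base change of a classical newform of weight $n+2$ whose level is a power of $3$.
\end{theorem}

So the question of \cite{FGT} has a positive answer over $\Q(\sqrt{-3})$, with no exceptional weight, and for all the groups between $\Gamma(3)$ and $\Gamma$. We do not treat other fields. Over $\Q(\sqrt{-7})$ and $\Q(\sqrt{-11})$, exceptional weights do occur \cite{FGT}.

\subsection*{Congruences}
Fix an isomorphism $\C\cong\overline\Q_3$. Let $v$ be the valuation with $v(3)=1$, and let $F=K_\p\subset\overline\Q_3$. The first of the two statements behind theorem~\ref{basechange} is a congruence whose modulus does not depend on the weight.

\begin{theorem}\label{congruence}
Every eigenform in $\Homol^1_\cusp(\Gamma(3);E_n)$ satisfies
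$$v\bigl(a_l-1-N(l)^{n+1}\bigr)\ge 3/2\quad\text{for all }l.$$
\end{theorem}

Over $\Q$, congruences of this kind were obtained by Hatada \cite{Hatada} from period polynomials. Our proof starts from the fact that the homology of $\Gamma(3)$ comes from its cusps, which reflects that $\Gamma(3)$ is a link group \cite{BR}. This alone gives the congruence modulo $3$, which is just too weak for our purpose. A closer look at $\Homol_1(\Gamma(3);\F_3)$ gains the missing factor $\sqrt{-3}$.

\subsection*{Galois representations}
The second statement concerns only Galois groups. Let $c\in G_\Q$ be a complex conjugation, and put $\rho^c(g)=\rho(cgc^{-1})$.

\begin{theorem}\label{rigidity}
Let $\rho\colon G_K\to\SL_2(\overline\Q_3)$ be continuous and unramified outside $\p$, with $v(\tr\rho(g)-2)\ge3/2$ for all $g$. If $\rho|_{G_F}$ has the same Sen weights at the two embeddings of $F$, then $\tr\rho^c=\tr\rho$.
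\end{theorem}

The idea of playing the equality of the two weights against the geometry of a deformation space is due to Calegari and Mazur \cite{CM}. They, and later Serban \cite{Serban}, used it to show that certain ordinary $p$-adic families contain only finitely many classical Bianchi forms. Here there is no ordinarity hypothesis. Theorem~\ref{congruence} confines all eigenforms to one small polydisc, and there we can determine the locus of equal weights exactly.

\section{Modular symbols}

Let $\Gamma'\subset\Gamma$ be a subgroup and $M$ a $\Gamma'$-module. A \emph{modular symbol} for $\Gamma'$ is a map $\Phi\colon\PP^1(K)^2\to M$ such that
$$\Phi(\alpha,\beta)+\Phi(\beta,\delta)=\Phi(\alpha,\delta),\qquad \Phi(g\alpha,g\beta)=g\,\Phi(\alpha,\beta)\quad(g\in\Gamma').$$
We call the pairs $(g\infty,g0)$ with $g\in\Gamma$ \emph{edges}. Since $\ringO$ is Euclidean, any two cusps are joined by a chain of edges. We write $[u]$ for the cusp of a primitive vector $u\in\ringO^2$. The reduction maps $\Gamma\to\SL_2(\ringO/\mathfrak a)$ are onto, and primitive vectors which are congruent modulo $\mathfrak a$ lie in the same $\Gamma(\mathfrak a)$-orbit.

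\begin{lemma}\label{group}
\emph{(a)} If $\Phi$ is a modular symbol for $\Gamma(3)$ with values in a trivial module, then $\Phi(\alpha,\gamma\alpha)=0$ for all cusps $\alpha$ and all $\gamma\in\Gamma(3)$.

\emph{(b)} Let $h$ be a homomorphism from $\Gamma(3)$ to an $\F_3$-vector space which vanishes on the unipotent elements of $\Gamma(\p^3)$. Then $h(g\gamma g^{-1})=h(\gamma)$ for all $\gamma\in\Gamma(\p^3)$ and $g\in\Gamma$.
\end{lemma}

\begin{proof}
(a) The $\Gamma(3)$-orbits of cusps are the twelve points of $P=\PP^1(\ringO/3)$. They fall into four fibres of three points over $\PP^1(\F_3)$. Join two points of $P$ when they lie in different fibres. Every ordered pair of joined points lifts to an edge. The lift is unique modulo $\Gamma(3)$, because every diagonal element of $\SL_2(\ringO/3)$ lifts to a diagonal element of $\Gamma$. So $\Phi$ defines a $1$-cochain on this graph.

Every triangle of the graph is a translate of some $(\infty,0,\varepsilon)$ with $\varepsilon\in\ringO^\times$, and hence lifts to a triangle of edges. Our cochain is therefore a cocycle on the join of the four fibres. This join is simply connected, so the cocycle is the coboundary of a function $\varphi$ on $P$. Following a chain of edges, we get $\Phi(\alpha,\beta)=\varphi(\beta)-\varphi(\alpha)$ for all cusps, which proves (a).

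(b) Let $A$ be the quotient of $\Homol_1(\Gamma(3);\F_3)$ by the classes of the unipotent elements of $\Gamma(\p^3)$. For a primitive vector $u=(x,y)^{\mathsf T}$, put
$$e_u=\begin{pmatrix}-xy&x^2\\-y^2&xy\end{pmatrix},\qquad\text{so that } ge_ug^{-1}=e_{gu}\text{ for }g\in\Gamma.$$
The stabiliser of $[u]$ in $\Gamma(3)$ consists of the matrices $1+3re_u$ with $r\in\ringO$. If $p[u]\in A$ is the class of $1+3e_u$, then the class of $1+3re_u$ is $(r\bmod\p)\,p[u]$. Squares of units are $1$ modulo $\p$, so $p$ is a function on $P$.

The values of $p$ span $A$. Indeed, let $A'$ be the quotient of $A$ by their span, and $h'\colon\Gamma(3)\to A'$ the natural surjection. As $h'$ kills the cusp stabilisers, there is a function $\psi$ on the cusps with $\psi(\gamma\alpha)=\psi(\alpha)+h'(\gamma)$. Applying (a) to the symbol $\psi(\beta)-\psi(\alpha)$ gives $h'=0$.

Let $u_1,\dots,u_4$ be the vectors $(1,0)$, $(1,-1)$, $(0,1)$, $(1,1)$. The product of the four matrices $1+3e_{u_i}$ is
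\begin{equation}\label{relation}
\begin{pmatrix}1&3\\0&1\end{pmatrix}\begin{pmatrix}4&3\\-3&-2\end{pmatrix}\begin{pmatrix}1&0\\-3&1\end{pmatrix}\begin{pmatrix}-2&3\\-3&4\end{pmatrix}=1.
\end{equation}
Choose $w_i$ with $\det(u_i,w_i)=1$. For $x\in\F_3$, let $p_i(x)$ be the value of $p$ at the point $[u_i+\sqrt{-3}\,xw_i]$ of the $i$-th fibre. An element $1+\sqrt{-3}\,X$ of $\Gamma(\p)/\Gamma(3)\cong\mathfrak{sl}_2(\F_3)$ moves $[u_i]$ to the point with parameter $x_i=\det(u_i,Xu_i)$. As $X$ varies, $\det(u,Xu)$ runs through all binary quadratic forms over $\F_3$, and $(x_1,\dots,x_4)$ runs through the hyperplane $\sum x_i=0$. Conjugating \eqref{relation}, we obtain
$$p_1(x_1)+p_2(x_2)+p_3(x_3)+p_4(x_4)=0\quad\text{whenever }x_1+x_2+x_3+x_4=0.$$
Put $d_i(x)=p_i(x)-p_i(0)$. Then $d_i(x)=-d_j(-x)$ for $i\neq j$. So $d_i$ is independent of $i$ and $d_i(-1)=-d_i(1)$. Hence $A$ is spanned by $p_1(0)$, $p_2(0)$, $p_3(0)$ and $d_1(1)$.

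Now $A$ surjects onto $\Gamma(3)/\Gamma(\p^3)\cong\F_3^3$, and the kernel is the image of $\Gamma(\p^3)$. This image thus has order at most $3$. The group $\SL_2(\ringO/3)$ acts on it by conjugation through a character of order at most $2$. This character is trivial, because $\SL_2(\ringO/3)$ is generated by elementary matrices of order $3$. As $h$ factors through $A$, we have proved (b).
\end{proof}

\begin{proof}[Proof of theorem~\ref{congruence}]
The map sending a symbol $\Phi$ to the cocycle $\gamma\mapsto\Phi(\alpha,\gamma\alpha)$ is Hecke equivariant, and its image contains the cuspidal cohomology. So the system $(a_l)$ occurs in the finite-dimensional space of $E_n$-valued symbols for $\Gamma(3)$. On this space,
$$T_l\Phi(\alpha,\beta)=\sum_j(l\,g_j^{-1})\,\Phi(g_j\alpha,g_j\beta),$$
where the matrices $g_j\equiv1\bmod3$ represent the $N(l)+1$ classes in $\Gamma\backslash\{g\in M_2(\ringO):\det g=l\}$. Fix $l$, write $N=N(l)$, and let $m\in1+3\ringO_F$ be the square root of $l$. Multiplying $g_j$ on the left by elements of $\Gamma$, we may assume that $g_j/m\equiv1\bmod\p^3$.

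Let $R$ be the ring of integers of a finite extension of $F$ containing the eigenvalues. Let
$$L=\Sym^nR^2\otimes\overline{\Sym^nR^2}\otimes R[\SL_2(\ringO/3)],$$
where $\SL_2(\ringO_F)$ acts on the middle factor through the non-trivial automorphism of $F$. For $i=2,3$, the matrices congruent to $1$ modulo $\p^i$ act trivially on $L/\p^iL$. By Shapiro's lemma, we obtain a non-zero symbol $\Phi$ for the full group $\Gamma$, with values in $L[1/3]$, such that
\begin{equation}\label{hecke}
\sum_j(g_j/m)^{-1}\Phi(g_j\alpha,g_j\beta)=\tau\,\Phi(\alpha,\beta),\qquad\tau=a_lN^{-n/2}.
\end{equation}
Here $N^{1/2}\in1+3\Z_3$. All values of $\Phi$ are sums of translates of $\pm\Phi(0,\infty)$. After scaling, they lie in $L$ and $\Phi(0,\infty)$ is a primitive vector. In particular, $\tau\in R$.

\emph{Step 1: the periods.} Lemma~\ref{group}(a), applied modulo $3$, gives
\begin{equation}\label{mod3}
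\Phi(\alpha,\gamma\alpha)\in3L\qquad(\gamma\in\Gamma(3)).
\end{equation}
So $h(\gamma)=\Phi(\infty,\gamma\infty)$ defines a homomorphism from $\Gamma(3)$ to the $\F_3$-vector space $3L/\p^3L$. The identity
$$\Phi(\alpha,\gamma\alpha)=\Phi(\infty,\gamma\infty)+(\gamma-1)\Phi(\infty,\alpha)$$
shows that for $\gamma\in\Gamma(\p^3)$, we have $\Phi(\alpha,\gamma\alpha)\equiv h(\gamma)\bmod\p^3L$ for every cusp $\alpha$. Consequently, $h$ vanishes on the unipotent elements of $\Gamma(\p^3)$, and $h(g\gamma g^{-1})=g\,h(\gamma)$ for $g\in\Gamma$ and $\gamma\in\Gamma(\p^3)$. By lemma~\ref{group}(b),
\begin{equation}\label{modp3}
(1-g)\,\Phi(\alpha,\gamma\alpha)\in\p^3L\qquad(g\in\Gamma,\ \gamma\in\Gamma(\p^3)).
\end{equation}

\emph{Step 2: a function on the cusps.} Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so that $(1-S)\Phi(0,\infty)=2\Phi(0,\infty)$. Choose a linear form $\lambda\colon L\to R$ with $\lambda(\Phi(0,\infty))=1$, and define
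$$f(\alpha)=\lambda\bigl((1-S)\Phi(0,\alpha)\bigr)\in R/\p^3R.$$
Then $f(\infty)-f(0)=2$ is a unit. By \eqref{modp3}, $f$ is $\Gamma(\p^3)$-invariant, so we may regard it as a function of primitive vectors modulo $\p^3$. By \eqref{hecke}, the function $\sum_jf(g_j\alpha)-\tau f(\alpha)$ is constant.

\emph{Step 3: the Hecke operator.} Let $u\in\ringO^2$ be primitive. The vector $g_ju$ is congruent to $mu$ modulo $\p^3$. It is primitive for $N$ values of $j$, and it is $l$ times a primitive vector for the remaining one. Hence
$$\sum_jf(g_j[u])=Nf(mu)+f(m^{-1}u).$$
Choose $\gamma\in\Gamma(3)$ with $\gamma u\equiv mu\bmod\p^3$, and put $\alpha=[u]$. By \eqref{mod3},
$$\Phi(\alpha,\gamma\alpha)-\Phi(\gamma^{-1}\alpha,\alpha)=(\gamma-1)\Phi(\gamma^{-1}\alpha,\alpha)\in9L.$$
So $f(mu)-f(u)=f(u)-f(m^{-1}u)$, and this common difference is divisible by $3$. Since $N\equiv1\bmod3$, we conclude that $\sum_jf(g_j\alpha)=(N+1)f(\alpha)$.

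Thus $(N+1-\tau)f$ is constant, which forces $\tau\equiv N+1\bmod\p^3R$. Finally,
$$1+N^{n+1}-N^{n/2}(N+1)=(N^{n/2}-1)(N^{n/2+1}-1)\equiv0\bmod9.\qedhere$$
\end{proof}

\section{Sen weights}

Let $C$ be the completion of $\overline\Q_3$, and put $|x|=3^{-v(x)}$. Let $V$ be a continuous representation of $G_F$ over a finite extension $E\subset\overline\Q_3$ of $F$. Its \emph{weights} are the eigenvalues of Sen's operator on $V\otimes_FC$, normalised so that the cyclotomic character has weight $1$. The weights at the other embedding are obtained by letting $F$ act on $V$ through its non-trivial automorphism. For a representation $\rho$ of $G_K$, they are the weights of $\rho^c$. We use the following standard facts.

\begin{itemize}
\item[(S1)] The weights depend only on the semisimplification, add under tensor products, and sum to the weight of the determinant. For a Hodge--Tate representation, they are the Hodge--Tate weights \cite{Sen80}.
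\item[(S2)] If $0$ is a weight, then $(V\otimes_FC)^{G_F}\ne0$ \cite{Sen80}.
\item[(S3)] For a continuous representation over an affinoid $E$-algebra $\mathcal A$, there is a monic polynomial over $\mathcal A$ whose roots at each point are the weights at that point \cite{Sen88,BC}.
\end{itemize}

\subsection*{The Galois group}
Let $G$ be the Galois group of the maximal pro-$3$ extension of $K$ unramified outside $\p$. Class field theory gives an isomorphism $\iota\colon G^{\rm ab}\to1+3\ringO_F$ with $\iota(\mathrm{Frob}_l)=l$. Write
$$\log\iota=3\,\xi_++3\sqrt{-3}\,\xi_-.$$
Then $(\xi_+,\xi_-)$ identifies $G^{\rm ab}$ with $\Z_3^2$, and $c$ acts on $\xi_\pm$ by the sign $\pm$. The character $\iota$ belongs to the algebraic Hecke character $(l)\mapsto l$. So $\iota$ has weight $1$ and its conjugate $\bar\iota$ has weight $0$. By linearity, for $v(s),v(t)>1/2$,
\begin{equation}\label{abelian}
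\exp(s\xi_++t\xi_-)\quad\text{has weight}\quad\frac s6+\frac t{6\sqrt{-3}}.
\end{equation}

It is well known that $G$ is a free pro-$3$ group of rank $2$. Indeed, for the full Galois group unramified outside $\p$, with coefficients $\F_3$, Tate's Euler characteristic formula \cite[Ch.~VIII]{NSW} reads $h^0-h^1+h^2=-1$. As $h^1=2$, we get $h^2=0$, and hence $\Homol^2(G;\F_3)=0$.

Choose $g\in G$ with $\xi_+(g)=\xi_-(g)=1$. Put $b=(g\,cg^{-1}c^{-1})^{1/2}$ and $a=b^{-1}g$. Then $a,b$ is a basis of $G$, dual to $\xi_+,\xi_-$, and
\begin{equation}\label{involution}
cac^{-1}=a,\qquad cbc^{-1}=b^{-1}.
\end{equation}

\subsection*{Values which the weights omit}
The next lemma follows Tate's method \cite{Tate}. We replace the cyclotomic tower by the anticyclotomic one, whose normalised traces have norm $1$.

\begin{lemma}\label{omit}
Let $\rho\colon G_F\to\GL_2(E)$ be continuous, and suppose that for all $g$, the entries of $\rho(g)-1$ have valuation at least $3/5$. Then $\rho$ has no weight $w$ with $-1<v(w)<-9/10$.
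\end{lemma}

\begin{proof}
Let $F_\infty=\bigcup F_j$ be the extension of $F$ cut out by $\xi_-$, with $[F_j:F]=3^j$. By local class field theory, $\xi_-$ is given on $\ringO_F^\times$ by
$$u\longmapsto\pm\frac{\log u-\overline{\log u}}{6\sqrt{-3}}.$$
It maps both $1+\p^{2j+2}$ and $1+\p^{2j+3}$ onto $3^j\Z_3$. So $F_\infty/F$ is a totally ramified $\Z_3$-extension with upper ramification breaks $3,5,7,\dots$, and its lower breaks are $3,9,27,\dots$. The break of $F_{j+1}/F_j$ is thus $3^{j+1}=3e_j/2$, where $e_j=2\cdot3^j$ is the absolute ramification index of $F_j$. This is the largest possible break, and it occurs only for the cube root of a uniformiser \cite[Ch.~III, \S2]{FV}. Hence $F_{j+1}=F_j(\theta_j)$, with $\theta_j^3$ a uniformiser of $F_j$.

Put $Y_j=F_j\theta_j\oplus F_j\theta_j^2$, which is the kernel of the trace from $F_{j+1}$ to $F_j$. The valuations of the non-zero elements of $F_j$, $F_j\theta_j$ and $F_j\theta_j^2$ are pairwise different. So the decomposition
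$$F_\infty=F\oplus Y_0\oplus Y_1\oplus\cdots$$
is orthogonal, meaning that the norm of a sum is the largest norm of its components. It is preserved by an element $\gamma\in G_F$ with $\xi_-(\gamma)=1$. The power $\gamma^{3^j}$ acts on $F_j\theta_j$ and $F_j\theta_j^2$ by the primitive cube roots of unity. As $\gamma$ is an isometry, for $x\in Y_j$ we get
\begin{equation}\label{expand}
|(\gamma-1)x|\ge|(\gamma^{3^j}-1)x|=3^{-1/2}|x|.
\end{equation}

Suppose now that $w$ is a weight with $-1<v(w)<-9/10$, and enlarge $E$ to contain it. Put $t=6\sqrt{-3}\,w$, so that $3^{-3/5}<|t|<3^{-1/2}$. We give $E\otimes_FC$ the tensor product norm. It can be computed coordinatewise in an orthogonal $F$-basis of $E$, and multiplication by $e\in E$ scales it by $|e|$. So \eqref{expand} holds on $E\otimes_FY_j$. Since $|e^t-1|=|t|<3^{-1/2}$, and since $\gamma$ is trivial on $F$, orthogonality gives
\begin{equation}\label{resolvent}
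|(\gamma-e^t)x|\ge|t|\,|x|\qquad\text{for all }x\in E\otimes_FF_\infty.
\end{equation}

By \eqref{abelian}, the character $\psi=\exp(t\xi_-)$ has weight $w$. By (S2), there is a non-zero vector $\mathbf y\in(E\otimes_FC)^2$ with $\rho(g)\,g(\mathbf y)=\psi(g)\mathbf y$ for all $g\in G_F$. A coordinate $y$ of $\mathbf y$ of largest norm satisfies
\begin{equation}\label{almost}
|g(y)-\psi(g)y|\le3^{-3/5}|y|\qquad(g\in G_F).
\end{equation}
Choose $\kappa>1$ with $\eta:=\kappa\,3^{-3/5}<|t|$. By \cite[\S3.2, Proposition~9]{Tate}, every finite Galois extension of $F_\infty$ contains an element $\mu$ of trace $1$ with $|\mu|\le\kappa$. Approximate $y$ closely by some $y'$ whose coordinates lie in such an extension, and let $x\in E\otimes_FF_\infty$ be the trace of $\mu y'$. Then
$$x-y'=\sum_gg(\mu)\,(g(y')-y'),$$
where $g$ runs through the Galois group of that extension. As $\psi$ is trivial on $G_{F_\infty}$, \eqref{almost} gives $|x-y|\le\eta|y|$. Hence $|x|=|y|$, and \eqref{almost} for $g=\gamma$ gives $|(\gamma-e^t)x|\le\eta|x|$. This contradicts \eqref{resolvent}.
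\end{proof}

\begin{proof}[Proof of theorem~\ref{rigidity}]
\emph{Step 1: a family of representations.} Let $B$ be the polydisc
$$v(s)\ge3/5,\qquad v(t)\ge3/5,\qquad v(z)\ge6/5.$$
Fix $\mu\in\overline\Q_3$ with $v(\mu)=3/5$, and put $\Delta(s,t)=(e^s-e^{-s})(e^t-e^{-t})$. The matrices
$$\rho_{s,t,z}(a)=\begin{pmatrix}e^s&\mu\\0&e^{-s}\end{pmatrix},\qquad
\rho_{s,t,z}(b)=\begin{pmatrix}e^t&0\\(z-\Delta)/2\mu&e^{-t}\end{pmatrix}$$
are congruent to $1$ modulo $\mu$. As $G$ is free, they define a continuous representation of $G$ over the affinoid algebra of $B$, which is trivial modulo $\mu$. We have
\begin{equation}\label{traces}
\tr a=e^s+e^{-s},\qquad\tr b=e^t+e^{-t},\qquad\tr(ab)-\tr(ab^{-1})=z.
\end{equation}
In $\SL_2$, we have $\tr(ab)+\tr(ab^{-1})=\tr a\,\tr b$, and the trace of any word in $a,b$ is a polynomial in $\tr a$, $\tr b$ and $\tr(ab)$. So the three quantities \eqref{traces} determine a continuous representation $G\to\SL_2(\overline\Q_3)$ up to semisimplification. In particular, by \eqref{involution}, $\rho_{s,t,z}^c$ has the same semisimplification as $\rho_{s,t,-z}$.

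\emph{Step 2: a bound on the weights.} By (S1) and (S3), the weights of $\rho_{s,t,z}$ are the two square roots of $W(s,t,z)$, for an analytic function $W$ on $B$. We have $W(0,0,0)=0$. By lemma~\ref{omit}, $W$ takes no value with valuation strictly between $-2$ and $-9/5$. On the other hand, a power series on the closed unit disc which vanishes at $0$ maps this disc onto a disc centred at $0$. Restricting $W$ to the lines through the origin, we see that $v(W)\ge-9/5$ on all of $B$. Therefore
\begin{equation}\label{cauchy}
W=\sum_{j\ge0}w_j(s,t)\,z^j,\qquad v(w_j(s,t))\ge-\tfrac95-\tfrac65j.
\end{equation}

\emph{Step 3: the odd part.} We have
$$W(s,t,z)-W(s,t,-z)=2z\,U(s,t,z),\qquad U=\sum_{i\ge0}w_{2i+1}(s,t)\,z^{2i}.$$
Let $B'\subset B$ be the smaller polydisc $v(s),v(t)\ge3/4$, $v(z)\ge3/2$. On $B'$, the terms of $U$ with $i\ge1$ have, by \eqref{cauchy}, valuation at least
\begin{equation}\label{tail}
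-\tfrac95-\tfrac65(2i+1)+3i=-3+\tfrac35i\ge-\tfrac{12}5>-\tfrac52.
\end{equation}
The representation $\rho_{s,t,\Delta}$ is triangular, with diagonal characters $\exp(\pm(s\xi_++t\xi_-))$. By \eqref{traces}, the semisimplification of $\rho_{s,t,-\Delta}$ is the sum of the characters $\exp(\pm(s\xi_+-t\xi_-))$. So \eqref{abelian} gives
$$2\Delta\,U(s,t,\Delta)=\Bigl(\frac s6+\frac t{6\sqrt{-3}}\Bigr)^2-\Bigl(\frac s6-\frac t{6\sqrt{-3}}\Bigr)^2=\frac{st}{9\sqrt{-3}}.$$
Let $v(s),v(t)\ge3/4$ and $st\neq0$. Then $v(\Delta)=v(st)\ge3/2$, so $(s,t,\Delta)$ lies in $B'$ and $v(U(s,t,\Delta))=-5/2$. By \eqref{tail}, $v(w_1(s,t))=-5/2$, and by continuity this also holds when $st=0$. Using \eqref{tail} again, we find that $v(U)=-5/2$ everywhere on $B'$. Hence on $B'$, the equality $W(s,t,z)=W(s,t,-z)$ implies $z=0$.

\emph{Step 4: conclusion.} Let $\rho$ be as in the theorem. Its residual image consists of unipotent matrices. So its image is a pro-$3$ group, and $\rho$ factors through $G$. An eigenvalue $x$ of $\rho(g)$ satisfies $(x-1)^2=x(\tr\rho(g)-2)$, so $v(x-1)\ge3/4$. Let $s$ and $t$ be the logarithms of an eigenvalue of $\rho(a)$ and of $\rho(b)$, and let $z=\tr\rho(ab)-\tr\rho(ab^{-1})$. Then $(s,t,z)\in B'$, and $\rho$ has the same semisimplification as $\rho_{s,t,z}$. The hypothesis on the weights says that $W(s,t,z)=W(s,t,-z)$. So $z=0$, which means that $\tr\rho^c=\tr\rho$.
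\end{proof}

\section{Base change}

Let $\mathcal U\subset\GL_2(\widehat\ringO)$ be the principal congruence subgroup of level $3$. The ray class group of $K$ modulo $3$ is trivial, and $\GL_2(K)\cap\mathcal U=\Gamma(3)$. Therefore \cite{Harder}
\begin{equation}\label{harder}
\Homol^1_\cusp(\Gamma(3);E_n)=\bigoplus_\pi\pi_f^{\mathcal U},
\end{equation}
where $\pi$ runs through the cuspidal automorphic representations of $\GL_2$ over $K$ which are cohomological for $E_n$. The triviality of the ray class group also shows that the central character of each $\pi$ occurring here is a power of the norm.

For such $\pi$, Galois representations were constructed by Harris, Soudry and Taylor \cite{HST,Taylor} and by Berger and Harcos \cite{BH}. We use them in the form proved by Mok \cite[Theorem~1.1 and \S5]{Mok}:

\smallskip\noindent
\emph{There is a continuous representation $r\colon G_K\to\GL_2(\overline\Q_3)$, unramified outside $\p$, such that $r(\mathrm{Frob}_l)$ has characteristic polynomial $X^2-a_lX+N(l)^{n+1}$ for all $l$, and such that $r|_{G_F}$ is Hodge--Tate with weights $0$ and $n+1$ at both embeddings of $F$.}

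\begin{proof}[Proof of theorem~\ref{basechange}]
The cyclotomic character $\chi$ of $G_K$ takes its values in $1+3\Z_3$, so it has a square root with values there. Put $\rho=r\otimes\chi^{-(n+1)/2}$. This representation has determinant $1$, and weights $\pm(n+1)/2$ at both embeddings. By theorem~\ref{congruence},
$$\tr\rho(\mathrm{Frob}_l)\equiv N(l)^{(n+1)/2}+N(l)^{-(n+1)/2}\equiv2\mod3\sqrt{-3}.$$
By Chebotarev's theorem, $v(\tr\rho(g)-2)\ge3/2$ for all $g$. Theorem~\ref{rigidity} now gives $\tr\rho^c=\tr\rho$, that is, $a_l=a_{\bar l}$ for all $l$.

By strong multiplicity one, $\pi$ is invariant under $\mathrm{Gal}(K/\Q)$. By Langlands' theorem \cite{Langlands}, it is the base change of a cuspidal representation of $\GL_2$ over $\Q$. The latter is unramified outside $3$, because $\pi$ and $K/\Q$ are. Its archimedean component is the discrete series of weight $n+2$, because its base change is $\pi_\infty$.
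\end{proof}

\begin{proof}[Proof of proposition~\ref{series}]
It remains to count lifts. This is done for all imaginary quadratic fields in \cite{FGT}, and we include the short argument for our case. Put $k=n+2$, and let $\epsilon$ be the quadratic character modulo $3$. We normalise the representations to be unitary, so that $\pi$ has trivial central character.

The space $\Homol^1_\cusp(\Gamma;E_n)$ consists of the $\SL_2(\ringO_F)$-invariants in \eqref{harder}. The component $\pi_\p$ has such invariants exactly when it is a twist of an unramified representation by a character, and they then form a line. This character has order at most $2$ on the units, because the central character is trivial. So the line is fixed by $\mathcal U$.

By theorem~\ref{basechange} and \cite{Langlands}, the representations $\pi$ correspond to pairs $\{f,f\otimes\epsilon\}$ of newforms of weight $k$ and $3$-power level, with nebentypus $1$ or $\epsilon$ and without complex multiplication by $K$. The condition on $\pi_\p$ says that the Langlands parameter of $f$ at $3$ has no monodromy, is tame, and sends the square of a generator of tame inertia to $\pm1$. The eigenvalues of this generator are stable under cubing, so there are three cases. In each, we give the generating series, indexed by $k$, of the number of contributing pairs. Put $D=(1-t^4)(1-t^6)$.

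\emph{Eigenvalues $(1,1)$ or $(-1,-1)$.} Exactly one member of the pair has level one. The series is $t^{12}/D$.

\emph{Eigenvalues $(1,-1)$.} Both members have level $3$ and nebentypus $\epsilon$. The cusp forms for $\Gamma_1(3)$ have the series $t^6/(1-t)(1-t^3)$, whose odd part is $(t^7+t^9)/(1-t^2)(1-t^6)$. There is one newform with complex multiplication when $k\equiv1\bmod6$, and none otherwise. Subtracting $t^7/(1-t^6)$ and halving, we get $t^9(1+t^2)/D$.

\emph{Eigenvalues $(i,-i)$.} Both members have level $9$ and trivial nebentypus, and are supercuspidal at $3$. Their type restricts to $\SL_2(\F_3)$ as the sum of the two characters of order $3$. So these newforms are counted by the cusp forms for $\SL_2(\Z)$ with these two characters. The latter are the multiples of the $8$th and $16$th powers of Dedekind's eta function by level one forms, and have the series $(t^4+t^8)/D$. There is one newform with complex multiplication when $k\equiv4\bmod6$, and none otherwise. Subtracting $t^4/(1-t^6)$ and halving, we get $t^8/D$.

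The sum of the three series is
$$\frac{t^8+t^9+t^{11}+t^{12}}{D}=\frac{t^8(1+t)}{(1-t^3)(1-t^4)},$$
and division by $t^2$ gives the first formula.

The quotient $\Homol^1/\Homol^1_\cusp$ has half the dimension of $\Homol^1(\Gamma_\infty;E_n)$, where $\Gamma_\infty$ is the stabiliser of the cusp $\infty$, see \cite{Serre,Harder}. The first cohomology of the unipotent subgroup of $\Gamma_\infty$ is two-dimensional, and $\mathrm{diag}(\varepsilon,\varepsilon^{-1})$ acts on it with the eigenvalues $\varepsilon^{\pm(2n+2)}$. So the quotient has dimension $1$ if $n\equiv2\bmod3$, and $0$ otherwise. Adding $t^2/(1-t^3)$ gives the second formula.
\end{proof}

\end{document}
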